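\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\vf}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\Clean}{\operatorname{Clean}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Id}{\mathrm{Id}}

\title[Generic regularity up to dimension five]{Generic regularity for the Signorini and fractional obstacle problems up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

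\begin{abstract}
We prove that, for $s\le1/2$ and every smooth obstacle, almost every member of a monotone family of solutions of the obstacle problem for $(-\Delta)^s$ in $\R^n$ has a smooth free boundary when $n\le5$. This includes the Signorini problem in $\R^6$. The result was known for $n\le3$. For $n\ge6$ the degenerate set has dimension less than $n-6+2s$ for almost every parameter. The proof requires neither a classification of the blow-ups of non-integer type nor their uniqueness. We compare the solutions centred at two degenerate points through the spectrum of the linearized problem, and we remove the leading term of their difference with rotations and dilations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$, and let $\vf\in C^\infty(\R^n)$ satisfy $\{\vf>0\}\Subset\R^n$. The obstacle problem for the fractional Laplacian is
\begin{equation}\label{frac}
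\min\{(-\Delta)^sv,\ v-\vf\}=0\quad\text{in }\R^n,\qquad v(x)\to0\quad\text{as }|x|\to\infty .
\end{equation}
For $s=1/2$ this is, locally, the Signorini problem in $\R^{n+1}$. By \cite{ACS,CSS}, a point of the free boundary $\partial\{v=\vf\}$ is either \emph{regular}, if $v-\vf$ grows there like $r^{1+s}$, or \emph{degenerate}, if it grows at most like $r^2$. The free boundary is a $C^\infty$ hypersurface near regular points \cite{JN,KRS}. The set $\Deg(v)$ of degenerate points can be as large as the rest of the free boundary \cite{FR}.

Degenerate points are nevertheless expected to be absent for almost every parameter in any monotone family of solutions. For the classical obstacle problem this is the one-parameter form of Schaeffer's conjecture. It was proved in dimension two by Monneau \cite{Mon} and up to dimension four by Figalli, Ros-Oton and Serra \cite{FRS}. Recent preprints of Kim \cite{Kim} and Hu \cite{Hu} treat dimensions five and six.

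For \eqref{frac}, Fern\'andez-Real and Ros-Oton \cite{FR} settled the case $n=1$. Fern\'andez-Real and Torres-Latorre \cite{FT} reached $n\le3$ for the Signorini problem with zero obstacle. Carducci and Colombo \cite{CC} then reached $n\le3$ for all $s$ and general obstacles, with the generic bound $\dim_\HH\Deg\le n-3-\alpha$ for $n\ge4$.

\subsection{The main result}
We gain two dimensions when $s\le1/2$.

\begin{theorem}\label{main}
Let $s\in(0,1/2]$, and let $v_t$ solve \eqref{frac} with obstacle $\vf-t$. There is $\kappa=\kappa(n,s)\in(0,2s)$ such that, for almost every $t\in[0,1]$:
\begin{itemize}
\item if $n\le5$, then $\Deg(v_t)=\emptyset$, and the free boundary is a $C^\infty$ hypersurface;
\item if $n\ge6$, then $\dim_\HH\Deg(v_t)\le n-6+\kappa$.
\end{itemize}
\end{theorem}

We do not settle the conjecture for $n\ge6$, and we prove nothing new for $s>1/2$. The restriction on $s$ is essential in Proposition~\ref{cones}~iv) and in the use of Lemma~\ref{spectrum}~ii).

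\subsection{Generic regularity for the extended problem}
Write $X=(x,y)\in\R^n\times\R$, $a=1-2s$ and $L_a=\operatorname{div}(|y|^a\nabla\,\cdot)$. By the extension of \cite{CS}, it is enough to study functions $u\in C(\overline B_1)$, even in $y$, with
\begin{equation}\label{thin}
u(\cdot,0)\ge\vf,\qquad L_au\le0\ \text{ in }B_1,\qquad L_au=0\ \text{ in }B_1\setminus\{y=0,\ u=\vf\}.
\end{equation}
A \emph{monotone family} is a family $(u_t)_{t\in[0,1]}$ of solutions of \eqref{thin} such that, for $t<t'$,
\begin{equation}\label{mono}
u_{t'}\ge u_t\ \text{ in }B_1,\qquad u_{t'}-u_t\ge t'-t\ \text{ on }\partial B_1\cap\{|y|\ge1/2\}.
\end{equation}
No regularity in $t$ is assumed.

\begin{theorem}\label{ext}
Let $s\in(0,1/2]$, let $\vf$ be smooth, and let $(u_t)$ be a monotone family. There is $\kappa=\kappa(n,s)\in(0,2s)$ such that:
\begin{itemize}
\item if $n\le5$, then
$\dim_\HH\{t:\Deg(u_t)\neq\emptyset\}\le\max\big\{\frac{n-1}5,\frac{n-2}{4-\kappa}\big\}<1$;
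\item if $n\ge6$, then $\dim_\HH\Deg(u_t)\le n-6+\kappa$ for almost every $t$.
\end{itemize}
\end{theorem}

\subsection{Outline of the paper and sketch of the proof}
Each degenerate point $x$ belongs to a unique parameter $t(x)$. As in \cite{FRS}, we split the degenerate points into sets of dimension at most $m$ on which $t(\cdot)$ is H\"older continuous with some \emph{cleaning exponent} $\beta$. Such a set is absent for almost every $t$ if $\beta>m$.

Near a point of frequency $\lambda$, the increment $u_{t'}-u_t$ is at least of order $(t'-t)r^{\omega}$, for some $\omega\in[0,2s]$. Comparing this with $r^\lambda$ gives $\beta=\lambda-\omega$, which can be as small as $2$. We improve it as follows.

\begin{itemize}
\item In Section~\ref{s:lin} we show that the solutions centred at two degenerate points at distance $\delta$ differ by $O(\delta r^\gamma)$ in $B_r$. Here $\gamma<\lambda$ is any number outside the spectra of the blow-ups.
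\item In Section~\ref{s:dim} we deduce the cleaning exponent $1+\gamma-\omega$. We also attach to each point a space $V(x)$ of almost invariant directions, which bounds the dimension.
\item In Section~\ref{s:sym} we treat the points where rotations, dilations and multiplication by constants can cancel the part of degree $\lambda$ of the difference. There the exponent becomes $\lambda+2-\omega$. This covers all points with $\dim V=n-1$, and the critical anomalous quadratic points, where the convergence to the blow-up is slower than any power.
\item In Section~\ref{s:poly} we approximate by sums of squares at the remaining critical points of frequency $2$ and $2+2s$.
\end{itemize}

The outcome is Table~\ref{tab}. In it, $p$ is the quadratic form defining the blow-up at a point of frequency $2$ or $2+2s$, and $F_k',F_k''$ are the sets of Proposition~\ref{poly}.

\begin{table}[ht]
\centering
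\begin{tabular}{|l|l|c|c|}
\hline
Frequency & Set & Dimension & Cleaning exponent\\
\hline
$\lambda\notin\{2,2+2s\}$ & $\dim V=n-1$ & $n-1$ & $5$\\
 & $\dim V\le n-2$ & $n-2$ & $4-\kappa$\\
\hline
$\lambda\in\{2,2+2s\}$ & $\dim V\le n-3$ & $n-3$ & $3$\\
 & $\dim V=n-2$, $\rank p=1$ & $n-2$ & $4$\\
 & $F_1'\cup F_2'$ & $n-1$ & $5$\\
 & $F_1''$ & $n-2$ & $4$\\
 & $F_2''$ & $n-3$ & $3$\\
\hline
\end{tabular}
\medskip
\caption{The splitting of the degenerate points of bounded frequency.}\label{tab}
\end{table}

Several ideas come from earlier work. Locating the spectrum of a slit cone by domain monotonicity is due to \cite{CC}. For $s=1/2$, Hu \cite[Section 10]{Hu} uses the absence of integer exponents to prove two-point estimates for the classical obstacle problem. Lemma~\ref{spectrum}~ii) and Proposition~\ref{first} at non-integer frequencies are the counterparts of those estimates. Three-annulus lemmas go back to Simon \cite{Sim}, and Jacobi fields on cylindrical cones are used to improve separation estimates in \cite{CMSW}. Section~\ref{s:poly} follows the polynomial Ansatz of \cite{FRS}; see \cite{FSe} for higher order approximation in the Signorini problem. The main new tools are Lemma~\ref{clean} and the normalization of Section~\ref{s:sym}, which avoid sharp logarithmic asymptotics.

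\section{Preliminaries}

\subsection{Notations}
From now on $s\le1/2$, so $a\ge0$. All functions are even in $y$, and $\R^n$ is identified with $\{y=0\}$. The spaces $L^2$ and $H^1$, and the capacity, refer to the weight $|y|^a$. We put
\[
\|v\|_r^2=\int_{B_1}|v(rX)|^2|y|^a\,dX .
\]
Constants may depend on a fixed base point and on fixed exponents, but not on radii or on the index of a sequence.

A polynomial $P$ on $\R^n$ has two extensions. The \emph{Neumann extension} is the $L_a$-harmonic polynomial with trace $P$. The \emph{Dirichlet extension} is the function $-|y|^{2s}(P+y^2P_1)$, with $P_1$ a polynomial, which is $L_a$-harmonic in $\{y\ne0\}$. Both are written $\widehat P$, and the type will be clear from the context. If $P\ge0$, both solve \eqref{thin} with zero obstacle.

Fix an even integer $K\ge n+20$, and set
\[
\widetilde\vf=\sum_{j=0}^{K/2-1}c_jy^{2j}\Delta^j\vf,\qquad c_0=1,\quad c_{j+1}=\frac{-c_j}{(2j+2)(2j+1+a)} .
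\]
Then $w_t=u_t-\widetilde\vf$ solves the problem with zero obstacle and a right-hand side $|y|^ay^{K-2}f(x)$. The function $f$ is smooth and independent of $t$. For a solution $u$ with zero obstacle we write
\[
\Lambda(u)=\{u=0\}\cap\R^n,\qquad \mu_u=-\lim_{y\downarrow0}y^a\partial_yu\ge0 .
\]
By \cite{CSS}, the functions $u$, $\nabla_xu$ and $y^a\partial_yu$ satisfy scale invariant H\"older estimates in $B_{r/2}\cap\{y\ge0\}$, in terms of $\|u\|_r+r^K$.

\subsection{Almgren's frequency function}
We use the truncated frequency function of \cite{GR}, in the form of \cite[Proposition 2.1]{CC}. At a free boundary point $x$ it is computed on a function that differs from $w_t$ by $O(|X-x|^{K-1})$. It is monotone in the radius, with constants that are uniform in $t$ and locally uniform in $x$. Integrating it gives, with the same uniformity,
\begin{equation}\label{quad}
|w_t(X)|\le C|X-x|^2\qquad\text{for }x\in\Deg(u_t).
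\end{equation}
Let $E=\bigcup_t\Deg(u_t)$. Given $x\in E$, we fix $r_0>0$ with $B_{16r_0}(x)\subset B_1$.

\begin{lemma}\label{incr}
Let $x\in\Deg(u_t)$ and $h=(u_{t'}-u_t)(x+\cdot)$. Put $\tau=\sup_{B_{2r_0}}|h|$. Then, for $r\le r_0$,
\begin{equation}\label{harn}
|t'-t|\le C\tau,\qquad \tau r^{2s}\le C\|h\|_r,\qquad \sup_{B_{2r}}|h|\le C\|h\|_r .
\end{equation}
If $x'\in\Deg(u_{t'})$ and $|x'-x|\le r_0$, then $\tau\le C|x'-x|$. In particular each $x\in E$ is degenerate for a unique parameter $t(x)$.
\end{lemma}

\begin{proof}
The function $|h|$ is $L_a$-subharmonic, and it is $L_a$-harmonic in $\{y\neq0\}$. Harnack chains give $|h|\le C(r/|y|)^N|h(0,r)|$ in $B_{3r}$, for some $N$. The local maximum principle \cite{FKS}, with a small exponent, improves this to $|h|\le C|h(0,r)|$ in $B_{2r}$.

Comparison with a solution vanishing on $\R^n$ gives $|h|\ge c|h(0,r)|(|y|/r)^{2s}$ in $B_{2r}$, as in \cite[Lemma 7.4]{CC}. Finally, \eqref{mono} gives $|h|\ge c|t'-t|$ on compact subsets of $\{y\ne0\}$. These facts prove \eqref{harn}.

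By \eqref{quad} and \eqref{harn}, $\tau\le Cr^{2-2s}\le Cr$ whenever $|x'-x|\le r\le r_0$.
\end{proof}

For $x\in E$ we write $u^x=w_{t(x)}(x+\cdot)$. A \emph{cone} is a non-zero homogeneous solution of \eqref{thin} in $\R^{n+1}$, with zero obstacle and degree at least $2$.

\begin{proposition}\label{freq}
Each $x\in E$ either satisfies $|u^x|\le C|X|^{K-10}$, or has a frequency $\lambda=\lambda(x)\in[2,K-10)$. In the second case we write $x\in E_0$, and the following hold.
\begin{itemize}
\item[i)] For every $\eps>0$ and $r\le r_0$, we have $c_\eps r^{\lambda+\eps}\le\|u^x\|_r\le Cr^\lambda$.
\item[ii)] Let $x_j\in E_0$, $x_j\to x$, $\lambda(x_j)\to\lambda$ and $r_j\to0$. Then a subsequence of $u^{x_j}(r_j\cdot)/\|u^{x_j}\|_{r_j}$ converges to a cone of degree $\lambda$. The convergence is locally uniform in $\{y\ge0\}$, together with $\nabla_x$ and $y^a\partial_y$.
\end{itemize}
\end{proposition}

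\begin{proof}
For $x_j=x$ this is \cite[Proposition 2.1]{CC}. In general $u^{x_j}\to u^x$ by Lemma~\ref{incr}, so the truncated frequencies converge at each fixed small radius. They are monotone and their limits at zero converge. Hence they converge to the same constant on the scales comparable to $r_j$, and the same compactness argument applies.
\end{proof}

The cones obtained with $x_j=x$ are the \emph{blow-ups} at $x$. They form a compact connected set.

\begin{proposition}\label{cones}
Let $q$ be a cone of degree $\lambda$.
\begin{itemize}
\item[i)] Exactly one of the following holds, for some integer $m\ge1$:
\begin{itemize}
\item (Neumann type) $\lambda=2m$, and $q$ is the Neumann extension of a polynomial $P\ge0$;
\item (Dirichlet type) $\lambda=2m+2s$, and $q$ is the Dirichlet extension of a polynomial $P\ge0$;
\item (mixed type) $\lambda$ lies in a compact subset of $(2m+1,2m+1+2s)$ that depends only on $n,s,m$.
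\end{itemize}
\item[ii)] If $q$ depends only on $(x_1,y)$, then $\lambda\in\{2m,2m+2s,2m+1+s\}$. For each such degree $q$ exists, and is unique up to a positive factor and a reflection. In the last case $\Lambda(q)$ is a half-space of $\R^n$.
\item[iii)] If $\lambda(x)\in\{2,2+2s\}$, then $r^{-\lambda(x)}u^x(r\cdot)\to\widehat{p_x}$ for a non-zero quadratic form $p_x\ge0$.
\item[iv)] The set $\Lambda(q)\cap\{\mu_q=0\}$ has zero capacity.
\end{itemize}
\end{proposition}

\begin{proof}
For i) see \cite{GR} and \cite[Theorem 1.6, Proposition 4.2]{CC}; the gap $(2m,2m+1)$ for $s=1/2$ is due to \cite{FSa}. For ii) see \cite[Appendix A]{FS}, and for iii) see \cite[Proposition 2.4, Theorem 1.4]{CC}.

We prove iv). By \cite[Theorem 1.1]{FS}, the free boundary of $q$ has locally finite $\HH^{n-1}$ measure. In the interior of $\Lambda(q)$ the function $\mu_q$ is real analytic, and by unique continuation it vanishes on no open set. So the set in iv) is $\sigma$-finite for $\HH^{n-1}$. Such sets have zero Newtonian capacity in $\R^{n+1}$, hence zero weighted capacity, because $a\ge0$.
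\end{proof}

The type of a point of $E_0$ is the type of its blow-ups.

\subsection{Geometric Measure Theory tools}
We write $F\in\Clean(\beta)$ if, for every $\beta'<\beta$, the set $F\subset E$ is a countable union of sets on which $|t(x')-t(x)|\le C|x'-x|^{\beta'}$.

For $F\subset E_0$ it suffices to check a pointwise condition. For each $\beta'<\beta$ and $x\in F$ there should be $\rho>0$ such that
\[
t(x')-t(x)\le|x'-x|^{\beta'}\qquad\text{for all }x'\in F\text{ with }|x'-x|+|\lambda(x')-\lambda(x)|\le\rho .
\]
Indeed, one then splits $F$ according to the size of $\rho$, and into small cells in the variables $(x,\lambda)$.

\begin{lemma}[{\cite[Proposition 7.3, Corollary 7.8]{FRS}}]\label{gmt}\
\begin{itemize}
\item[i)] Let $F\subset E_0$. Suppose that for every $x\in F$ and $r_j\to0$ there are a subsequence and a subspace $\Pi$, of dimension at most $m$, with the following property. If $x_j\in F$, $|x_j-x|\le r_j$ and $\lambda(x_j)\to\lambda(x)$, then all limit points of $(x_j-x)/r_j$ lie in $\Pi$. Then $\dim_\HH F\le m$.
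\item[ii)] If $\dim_\HH F\le m$ and $F\in\Clean(\beta)$, then $\dim_\HH t(F)\le m/\beta$. If also $m\ge\beta$, then $\dim_\HH(F\cap\Deg(u_t))\le m-\beta$ for almost every $t$.
\end{itemize}
\end{lemma}

\section{The linearized problem}\label{s:lin}

\subsection{Jacobi fields}
A \emph{Jacobi field} of a cone $q$ in $B_R$ is a function $J\in H^1_{\rm loc}(B_R)$ that is $L_a$-harmonic outside $\Lambda(q)$ and vanishes quasi-everywhere on $\Lambda(q)$. Separation of variables gives
\begin{equation}\label{modes}
J=\sum_{i\ge0}b_i|X|^{\gamma_i}\phi_i(X/|X|),\qquad \|J\|_r^2=\sum_{i\ge0}b_i^2r^{2\gamma_i}.
\end{equation}
Here the $\phi_i$ are the suitably normalized even Dirichlet eigenfunctions of $\partial B_1\setminus\Lambda(q)$. We call $\gamma_0<\gamma_1\le\dots$ the \emph{exponents} of $q$.

Since $\phi_0>0$ in $\{y\ne0\}$, \emph{a non-zero Jacobi field that does not change sign has $b_0\ne0$.}

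\begin{lemma}\label{spectrum}
Let $q$ be a cone.
\begin{itemize}
\item[i)] If $q$ is of Neumann (Dirichlet) type, its entire Jacobi fields of polynomial growth are the Neumann (Dirichlet) extensions $\widehat P$. The exponents are $\N$ (respectively $2s+\N$). If $\widehat P$ does not change sign, then $P$ is constant.
\item[ii)] If $q$ is of mixed type, its exponents lie in $\bigcup_{k\in\N}(k,k+2s)$, and $\gamma_1>1$. The supremum of $\gamma_0$ over the mixed cones with degree in a given interval $(2m+1,2m+1+2s)$ is less than $2s$.
\item[iii)] If $q$ depends only on $(x_1,y)$, then $\gamma_0\in\{0,s,2s\}$ and all exponents lie in $\gamma_0+\N$. In each of these degrees, the Jacobi fields that depend only on $(x_1,y)$ form a line.
\end{itemize}
\end{lemma}

\begin{proof}
In i), the set $\Lambda(q)$ either has zero capacity or equals $\R^n$. So the first two assertions are \cite[Lemma 5.5]{CC}. If $\widehat P$ has a sign, so does its part of highest degree, which must therefore have degree $\gamma_0$.

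We prove ii). By the min--max principle, $\gamma_i$ lies between the $i$-th Neumann and Dirichlet exponents. These are $k$ and $k+2s$ for the same integer $k$, with $k=0$ only for $i=0$ \cite[Lemmas 5.5, 5.6]{CC}.

Suppose the $i$-th eigenvalues of two nested problems coincide. Take a non-zero combination of the eigenfunctions of index at most $i$ of the more constrained problem, orthogonal to those of index less than $i$ of the other. It is an eigenfunction of both. So equality would give a non-zero Neumann extension $\widehat P$ with $P=0$ in the interior of $\Lambda(q)$, or a non-zero Dirichlet extension with $P=0$ outside $\Lambda(q)$.

Both sets are non-empty and open in $\R^n$, since otherwise the degree of $q$ would lie in $\N$ or in $2s+\N$. Hence $P=0$, and both inequalities are strict.

The normalized mixed cones with degree in a given interval form a compact set, by Proposition~\ref{cones}~i). The exponent $\gamma_0$ is upper semicontinuous on it, because a test function supported away from $\Lambda(q)$ is admissible for nearby cones. This proves the last assertion of ii).

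In iii) only the mixed type needs a proof. In the plane, the comparison above gives exactly one exponent in each interval $(k,k+2s)$. The planar solutions of degree $2m+1+s$, $m\ge0$, and their $x_1$-derivatives show that it is $k+s$. In $\R^{n+1}$, the derivatives of a Jacobi field in $x_2,\dots,x_n$ are Jacobi fields, by difference quotients. Differentiating a homogeneous field until it becomes planar shows that its degree lies in $s+\N$.
\end{proof}

We define
\[
\kappa=\sup\{\gamma_0(q):q\text{ is a cone with degree in }(3,3+2s)\}\in[s,2s).
\]
For $x\in E_0$, let $\omega(x)$ be the supremum of $\gamma_0$ over the blow-ups at $x$. A \emph{gap} at $x$ is a number in $(0,K-1)$ that is not an exponent of any blow-up at $x$.

By Lemma~\ref{spectrum}, all numbers slightly larger than $\omega(x)$ are gaps, and they are less than $\lambda(x)-1$. There is also the gap
\[
\sigma(x)=\begin{cases}\lfloor\lambda(x)\rfloor&\text{if $x$ is of mixed type},\\ \lambda(x)-1/2&\text{otherwise},\end{cases}
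\]
which lies in $(\lambda(x)-1,\lambda(x))$.

\subsection{The three-annulus lemma}
Let $\G$ be the group of maps
\[
Gv(x,y)=c\,v(b+\rho Ox,\rho y),\qquad c,\rho>0,\quad b\in\R^n,\quad O\in SO(n),
\]
and let $\G_0$ be the subgroup with $b=0$. These maps preserve the problem with zero obstacle, up to a change of the right-hand side. The Lie algebra $\g$ of $\G$ is spanned by the identity, the $\partial_{x_i}$, the infinitesimal rotations of $\R^n$, and $X\cdot\nabla$.

Fix $x\in E_0$, and put $u=u^x$ and $\lambda=\lambda(x)$. We consider four kinds of functions $v$, each with a number $A$ that measures its right-hand side:
\begin{itemize}
\item[(a)] $v=Yu$ with $Y\in\g$, and $A=|Y|$;
\item[(b)] $v\ge0$ lies in $H^1$, is $L_a$-harmonic outside $\Lambda(u)$ and vanishes on $\Lambda(u)$, and $A=0$;
\item[(c)] $v=u^{x'}-Gu$ with $x'\in E$ near $x$ and $G\in\G_0$ near $\Id$, and $A=|x'-x|+|G-\Id|$;
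\item[(d)] $v=u-\widehat P$ with $P\ge0$, and $A=1$.
\end{itemize}
In every case $L_a|v|\ge-CA|y|^{a+K-2}$. In (a) and (b) this holds because $v$ vanishes on $\Lambda(u)$ and solves the equation elsewhere; note that $Yu$ is continuous. In (c) and (d) it holds because the larger of two solutions does not touch the obstacle. The local maximum principle and Caccioppoli's inequality give
\begin{equation}\label{cacc}
\sup_{B_{r/2}}|v|+r\|\nabla v\|_{r/2}\le C(\|v\|_r+Ar^K).
\end{equation}
The same estimate holds with any other fixed ratio less than $1$ between the two radii.

\begin{lemma}\label{compact}
Let $r_j\to0$ and $R\ge1$, and let $v_j$ be as above, with $G_j\to\Id$ in case {\rm(c)}. Suppose that $\|v_j\|_{Rr_j}\le CN_j$ and $A_jr_j^K=o(N_j)$. In cases {\rm(c)} and {\rm(d)} suppose also that $\|v_j\|_{Rr_j}=o(\|u\|_{r_j})$. Then a subsequence of $v_j(r_j\cdot)/N_j$ converges in $L^2_{\rm loc}(B_R)$ to a Jacobi field of a blow-up at $x$.

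The same holds if $u$ is replaced by $u^{x_j}$, with $x_j$ as in Proposition~\ref{freq}~ii), and the blow-up by the cone given there.
\end{lemma}

\begin{proof}
By \eqref{cacc} a subsequence converges to some $J$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. We may assume that the normalized rescalings of $u$ converge to a cone $q$. In (c) and (d), both solutions converge to $q$ under this rescaling, together with their derivatives $y^a\partial_y$.

Near a point of $\R^n$ where $q>0$, these solutions are eventually positive, so $L_aJ=0$ there. Near a point where $\mu_q>0$ they eventually vanish on $\R^n$, and so does $J$. The rest of $\R^n$ has zero capacity by Proposition~\ref{cones}~iv).
\end{proof}

\begin{lemma}\label{three}
Let $\gamma$ be a gap at $x$, and put $M(r)=r^{-\gamma}\|v\|_r$. There is $\eta\in(0,r_0)$ such that
\begin{equation}\label{3a}
M(r/2)\le(1-\eta)\max\{M(r),M(r/4)\}+\eta^{-1}Ar^{K-\gamma}
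\end{equation}
holds for $r\le\eta$ in each of the following situations:
\begin{itemize}
\item in cases {\rm(a)} and {\rm(b)};
\item in case {\rm(c)} with $A\le\eta$, and in case {\rm(d)}, provided that $\|v\|_r\le\eta\|u\|_r$;
\item in case {\rm(c)} with $\gamma<\lambda$, $x'\in E_0$ and $A+|\lambda(x')-\lambda|\le\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that \eqref{3a} fails for some $v_j$ and $r_j$, with $\eta_j\to0$. In the first two situations apply Lemma~\ref{compact} with $N_j=\|v_j\|_{r_j/2}$. We obtain a Jacobi field $J\neq0$ in $B_1$ for which $m(r)=r^{-2\gamma}\|J\|_r^2$ satisfies $m(1/2)\ge\max\{m(1),m(1/4)\}$. But $\gamma$ is not an exponent, so \eqref{modes} gives $m(1)+m(1/4)>2m(1/2)$.

In the third situation we are thus left with the case $\|v_j\|_{r_j}\ge c\|u\|_{r_j}$. By Proposition~\ref{freq}~ii), a subsequence of $v_j(r_j\cdot)/\|v_j\|_{r_j}$ converges to a non-zero $\lambda$-homogeneous function. Hence $M(r_j/2)/M(r_j)\to2^{\gamma-\lambda}<1$, again a contradiction.
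\end{proof}

Assume that \eqref{3a} holds for all $r\le\rho$. We say that $v$ \emph{escapes} at the radius $r_1\le\rho$, for the gap $\gamma$, if
\[
M(r_1/2)>\max\{M(r_1),\,2\eta^{-2}Ar_1^{K-\gamma}\}.
\]
This is an open condition on $v$. By \eqref{3a} it implies $M(r_1/4)\ge\frac{1-\eta/2}{1-\eta}M(r_1/2)$. So $v$ escapes at every radius $2^{-i}r_1$, and $M(r)\to\infty$ as $r\to0$. Moreover
\begin{equation}\label{up}
\|v\|_r\ge cM(r_1/2)\,r^\gamma,\qquad \|v\|_{Rr}\le CR^\gamma\|v\|_r\qquad\text{for }r\le Rr\le r_1/2 .
\end{equation}
If $v$ escapes at no radius $2^{-i}\rho$, then induction gives
\begin{equation}\label{down}
\|v\|_r\le C(r/\rho)^\gamma(\|v\|_\rho+A\rho^K)\qquad\text{for }r\le\rho .
\end{equation}
Thus \eqref{down} holds whenever $\|v\|_r=O(r^\gamma)$. Otherwise $v$ escapes at all small dyadic radii. We will use three consequences.

\begin{itemize}
\item[(P1)] Consider a limit of $v_j(r_j\cdot)/\|v_j\|_{r_j}$ given by Lemma~\ref{compact}. If $v_j$ escapes at a radius much larger than $r_j$, the limit is a non-zero entire Jacobi field that contains only exponents less than $\gamma$. If $v_j$ satisfies \eqref{down} with $\rho=r_j$, the limit contains only exponents greater than $\gamma$.
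\item[(P2)] Let $[\gamma,\gamma']$ consist of gaps. Let $v$ be as in (a), or as in (d) with $\|v\|_r=o(\|u\|_r)$. If $\|v\|_r=O(r^\gamma)$, then $\|v\|_r=O(r^{\gamma'})$. Otherwise (P1) would give a non-zero field with exponents in $(\gamma,\gamma')$.
\item[(P3)] Put $\g_\gamma=\{Y\in\g:\|Yu\|_r=O(r^\gamma)\}$, and let $W\subset\g$ be a subspace with $W\cap\g_\gamma=0$. By compactness of the unit sphere of $W$, all $Yu$ with $Y\in W\setminus\{0\}$ escape at one common radius. In particular $\|Yu\|_r\ge c|Y|r^\gamma$ for small $r$.
\end{itemize}

\begin{corollary}\label{secant}
Let $\gamma<\lambda$ be a gap at $x$. Let $x'\in E_0$ and $G\in\G_0$, and suppose that $A=|x'-x|+|G-\Id|$ and $|\lambda(x')-\lambda|$ are small. Then $v=u^{x'}-Gu$ satisfies \eqref{down} for every $\rho\le\eta$, and
\[
\|u^{x'}-Gu\|_r\le CAr^\gamma\qquad\text{for }r\le r_0 .
\]
\end{corollary}

\begin{proof}
We may assume $\lambda(x')>\gamma$, so $\|v\|_r=O(r^\gamma)$ and \eqref{down} holds. Also $\|v\|_{r_0}\le CA$, by Lemma~\ref{incr} and the bounds on $\nabla_xu$ and $X\cdot\nabla u$.
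\end{proof}

\section{Dimension reduction and a first cleaning result}\label{s:dim}

We keep the notation $u=u^x$ and $\lambda=\lambda(x)$, and we put $\omega=\omega(x)$.

\begin{lemma}\label{lower}
For every $\gamma_*>\omega$ there is $c>0$ such that, for all $t'>t(x)$ and all small $r$, the function $h=(u_{t'}-u_{t(x)})(x+\cdot)$ satisfies $\|h\|_r\ge c\,(t'-t(x))\,r^{\gamma_*}$.
\end{lemma}

\begin{proof}
We may assume that $\gamma_*$ is a gap. Let $\Phi$ be the $L_a$-harmonic function in $B_{r_0}\setminus\Lambda(u)$ that vanishes on $\Lambda(u)$ and has a smooth non-zero datum $\ge0$ on $\partial B_{r_0}$, supported in $\{|y|>r_0/2\}$. The function $h\ge0$ is $L_a$-harmonic outside $\Lambda(u)$. Hence $h\ge c(t'-t(x))\Phi$.

Since $\Phi\ge c|y|^{2s}$ near the origin, there are $r_j\to0$ with $\|\Phi\|_{2r_j}\le C\|\Phi\|_{r_j}$. Along them Lemma~\ref{compact} gives a non-zero Jacobi field $J\ge0$, which must contain the exponent $\gamma_0<\gamma_*$. So $\Phi$ cannot satisfy \eqref{down} for the gap $\gamma_*$. Therefore it escapes, and \eqref{up} concludes the proof.
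\end{proof}

The next lemma converts an estimate on the difference of two centred solutions into an estimate on their parameters. The reason is that the increment has a sign, while no infinitesimal symmetry of $u$ is dominated by $\phi_0$.

\begin{lemma}\label{clean}
Let $0<\gamma<K-1$. Suppose that $x_j\in E$, $G_j\in\G_0$ and $d_j\to0$ satisfy
\[
|x_j-x|+|G_j-\Id|\le d_j,\qquad \|u^{x_j}-G_ju\|_r\le Cd_jr^\gamma\quad\text{for }d_j\le r\le r_0 .
\]
Put $h_j=(u_{t(x_j)}-u_{t(x)})(x+\cdot)$ and $r_j=d_j^{1-\eps}$, with $\eps\in(0,1)$. Then $\|h_j\|_{r_j}\le C_\eps d_jr_j^\gamma$. Consequently
\[
t(x_j)-t(x)\le d_j^{\,1+\gamma-\omega-o(1)} .
\]
\end{lemma}

\begin{proof}
Let $T_jv=v(\cdot-(x_j-x))$, and write $T_jG_j=e^{Y_j}$ with $Y_j\in\g$ and $|Y_j|\le Cd_j$. Then
\[
h_j=T_j(u^{x_j}-G_ju)+(e^{Y_j}u-u),\qquad e^{Y_j}u-u=\int_0^1e^{\theta Y_j}Y_ju\,d\theta .
\]
We bound $e^{\theta Y_j}Y_ju-Y_ju$ by the gradient estimate \eqref{cacc} for $Y_ju$. This gives
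\begin{equation}\label{lin}
\|h_j-Y_ju\|_r\le Cd_jr^\gamma+C\frac{d_j}r\|Y_ju\|_{4r}\qquad\text{for }r_j\le r\le r_0/4 .
\end{equation}
It therefore suffices to bound
\[
m_j=\max_{r_j\le r\le r_0}\frac{\|Y_ju\|_r}{d_jr^\gamma}.
\]
Suppose that $m_j\to\infty$ along a subsequence, and let $\rho_j$ attain the maximum. Since $\|Y_ju\|_r\le Cd_j$ for all $r$, we have $\rho_j\to0$.

By maximality and Lemma~\ref{compact}, the functions $(Y_ju)(\rho_j\cdot)/\|Y_ju\|_{\rho_j}$ converge, along a subsequence, to a non-zero entire Jacobi field $J$. By \eqref{lin}, the functions $h_j(\rho_j\cdot)/\|Y_ju\|_{\rho_j}$ have the same limit. So $J$ does not change sign, and it contains the exponent $\gamma_0$.

Now choose a gap $\gamma_*\in(\omega,\lambda-1)$. Every $Y\in\g$ satisfies $\|Yu\|_r=O(r^{\lambda-1})$, so $Y_ju$ satisfies \eqref{down} for $\gamma_*$. By (P1), $J$ contains only exponents greater than $\gamma_*$. This is a contradiction.

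The last assertion follows from Lemma~\ref{lower}, letting $\eps\to0$ and $\gamma_*\to\omega$.
\end{proof}

We define the space of almost invariant directions at $x$ by
\[
V(x)=\{e\in\R^n:\ \|\partial_eu^x\|_r=O(r^{\sigma(x)})\}.
\]
Since $\sigma(x)>\lambda-1$, every blow-up at $x$ is invariant along $V(x)$. No cone depends on $y$ alone, so $\dim V(x)\le n-1$. If $\lambda\in\{2,2+2s\}$, then $V(x)\subset\ker p_x$.

\begin{proposition}\label{first}\
\begin{itemize}
\item[i)] If $x_j\in E_0$, $x_j\to x$, $\lambda(x_j)\to\lambda(x)$ and $(x_j-x)/|x_j-x|\to e$, then $e\in V(x)$. Hence $\{x\in E_0:\dim V(x)\le m\}$ has Hausdorff dimension at most $m$.
\item[ii)] The points of frequency $2m$ or $2m+2s$ form a set in $\Clean(2m+1)$. The points of mixed type form a set in $\Clean(4-\kappa)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\delta_j=|x_j-x|$. By Corollary~\ref{secant}, Lemma~\ref{clean} applies with $G_j=\Id$, $d_j=\delta_j$ and any gap $\gamma<\lambda$.

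Take first $\gamma=\sigma(x)$, which is greater than $2s$. Then \eqref{harn} gives $\sup_{B_{2r_0}}|h_j|=o(\delta_j)$. Hence $(u^{x_j}-u)/\delta_j\to\partial_eu$ in $L^2(B_{r_0})$. Passing to the limit in Corollary~\ref{secant} gives $e\in V(x)$. The dimension bound follows from Lemma~\ref{gmt}~i).

For ii) we use the exponent $1+\gamma-\omega$ of Lemma~\ref{clean}. At points of Neumann or Dirichlet type we have $\lambda-\omega=2m$, and $\gamma$ may tend to $\lambda$. At points of mixed type we take $\gamma=\lfloor\lambda\rfloor$. The exponent is then at least $4-\kappa$ if $\lambda<4$, and at least $6-2s\ge5$ otherwise.
\end{proof}

\section{Cleaning by rotations and dilations}\label{s:sym}

\begin{proposition}\label{rigid}
Fix $\lambda$, and let $F$ be one of the following sets of points of $E_0$ with frequency $\lambda$:
\begin{itemize}
\item[(A)] the points with $\dim V(x)=n-1$;
\item[(B)] for $\lambda\in\{2,2+2s\}$, the points with $\dim V(x)=n-2$ and $\rank p_x=1$.
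\end{itemize}
Then $\omega\in\{0,s,2s\}$ is constant on $F$, and $F\in\Clean(\lambda+2-\omega)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{spectrum}, the exponents of the blow-ups at points of $F$ lie in $\omega+\N$, with $\omega$ determined by $\lambda$. So $(\lambda-1,\lambda)$ and $(\lambda,\lambda+1)$ consist of gaps. Fix $\eps\in(0,1/10)$. By (P2) and a countable decomposition of $F$, we may assume that
\begin{equation}\label{unif}
\|\partial_eu^{x'}\|_r\le C|e|r^{\lambda-\eps}\qquad\text{for all }x'\in F,\ e\in V(x'),\ r\le1/C .
\end{equation}
Fix $x\in F$, and put $u=u^x$, $V=V(x)$ and $\eps'=\eps^2/10$.

Let $\mathcal P$ be the space of $\lambda$-homogeneous Jacobi fields that are invariant along $V$. It does not depend on the blow-up. For the mixed type this holds because the blow-up is unique, by Proposition~\ref{cones}~ii) and connectedness. The dimension $N$ of $\mathcal P$ is $1$ in case (A) and $3$ in case (B).

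Let $\h\subset\g$ be spanned by the identity in case (A). In case (B) let it be spanned by the identity, $X\cdot\nabla$, and the generator $\partial_\theta$ of the rotations of the plane $V^\perp\subset\R^n$. Thus $\dim\h=N$.

\smallskip
\noindent\textbf{Step 1.} \emph{We have $\h\cap\g_{\lambda+1/2}=0$.} In case (A) this is Proposition~\ref{freq}~i).

In case (B), let $Z=\alpha_1+\alpha_2X\cdot\nabla+\alpha_3\partial_\theta$ belong to $\g_{\lambda+1/2}$. Blowing up gives $(\alpha_1+\lambda\alpha_2)p_x+\alpha_3\partial_\theta p_x=0$. Since $p_x$ has rank one, $p_x$ and $\partial_\theta p_x$ are linearly independent. So $Z=\alpha_2(X\cdot\nabla-\lambda)$.

If $\alpha_2\ne0$, integrating the derivative of $r^{-\lambda}u(r\cdot)$ gives $\|u-\widehat{p_x}\|_r=O(r^{\lambda+1/2})$. By \eqref{cacc} this implies $\ker p_x\subset V$. That is impossible, since $\dim\ker p_x=n-1$.

\smallskip
\noindent\textbf{Step 2.} \emph{The fields $Zu$ detect $\mathcal P$.} Choose $\zeta\in C_c^\infty(B_1\cap\{y>0\};\R^N)$ such that $\ell(J)=\int J\zeta$ is an isomorphism from $\mathcal P$ to $\R^N$. Put $\ell_\rho(v)=\ell(v(\rho\cdot))$. We claim that
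\begin{equation}\label{nondeg}
|\ell_\rho(Zu)|\ge c\|Zu\|_\rho\ge c'\rho^{\lambda+\eps'}|Z|\qquad\text{for }Z\in\h\text{ and small }\rho .
\end{equation}
The second inequality follows from Step 1, (P2) and (P3).

For the first, take unit vectors $Z_j\in\h$ and radii $\rho_j\to0$. By (P1) and (P3), with the gaps $\lambda\pm1/2$, any limit $J$ of $(Z_ju)(\rho_j\cdot)/\|Z_ju\|_{\rho_j}$ is non-zero and $\lambda$-homogeneous. For $e\in V$ the commutator $[\partial_e,Z_j]$ is a multiple of $\partial_e$. So \eqref{cacc} and \eqref{unif} give
\[
\rho_j\|\partial_eZ_ju\|_{\rho_j}\le C\rho_j^{\lambda+1-\eps}=o(\|Z_ju\|_{\rho_j}).
\]
Thus $J\in\mathcal P$ and $\ell(J)\ne0$, which proves \eqref{nondeg}.

\smallskip
\noindent\textbf{Step 3.} \emph{Normalization at a very small scale.} Let $x'\in F$ with $\delta=|x'-x|>0$ small, and put $u'=u^{x'}$. Let $\rho$ be a dyadic radius comparable to $\delta^{1/\eps}$. Then $\rho^{-\eps'}\le C\delta^{-\eps/10}$.

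Write a unit vector of $V(x')$ as $e+\nu$, with $e\in V$ and $\nu\perp V$. Then
\[
\partial_\nu u=\partial_{e+\nu}u'-\partial_eu-\partial_{e+\nu}(u'-u).
\]
We bound the left-hand side from below by (P2) and (P3). We bound the right-hand side from above by \eqref{unif}, \eqref{cacc} and Corollary~\ref{secant}. This gives
\[
c|\nu|\rho^{\lambda-1+\eps'}\le C\rho^{\lambda-\eps}+C\delta\rho^{\lambda-1-\eps'},\qquad\text{so that}\qquad|\nu|\le C\delta\rho^{-2\eps'} .
\]
Hence there is a rotation $O\in\G_0$, with $|O-\Id|\le C\delta\rho^{-2\eps'}$, such that $\widetilde u=O^{-1}u'$ satisfies \eqref{unif} for $e\in V$. Corollary~\ref{secant} gives $\|\widetilde u-u\|_\rho\le C\delta\rho^{\lambda-3\eps'}$.

Consider the map
\[
\Psi:\h\to\R^N,\qquad \Psi(Z)=\rho^{-\lambda}\ell_\rho(e^Zu).
\]
The group acts smoothly on the test function $\zeta$, and $\|u\|_{2\rho}\le C\rho^\lambda$. So $\Psi$ is bounded in $C^2$ near $0$, uniformly in $\rho$. By \eqref{nondeg}, $|D\Psi(0)^{-1}|\le C\rho^{-\eps'}$.

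Since $\delta\rho^{-5\eps'}\to0$ as $\delta\to0$, the inverse function theorem gives $Z\in\h$ with $|Z|\le C\delta\rho^{-4\eps'}$ and $\ell_\rho(e^Zu)=\ell_\rho(\widetilde u)$. Put
\[
G=Oe^Z,\qquad d=\delta^{1-\eps},\qquad v=\widetilde u-e^Zu=O^{-1}(u'-Gu).
\]
For small $\delta$ we have $\delta+|G-\Id|\le d$, and
\begin{equation}\label{norm}
\ell_\rho(v)=0,\qquad \|\partial_ev\|_\rho\le C|e|\rho^{\lambda-\eps}\quad\text{for }e\in V .
\end{equation}

\smallskip
\noindent\textbf{Step 4.} \emph{With $\gamma=\lambda+1-2\eps$, we have $\|v\|_r\le Cdr^\gamma$ for $\rho\le r\le r_0$.} For such $r$, Corollary~\ref{secant} and Proposition~\ref{freq}~i) give
\[
\|v\|_r\le Cd\rho^{-2\eps'}\|u\|_r=o(\|u\|_r).
\]
So \eqref{3a} holds for the gap $\gamma$ at all radii in $[\rho,\eta]$.

Suppose that the claim fails along a sequence $x'\to x$. Then the maximum of $r^{-\gamma}\|v\|_r/d$ over the dyadic radii in $[\rho,r_0]$ tends to infinity. By \eqref{3a} it is attained at $r=\rho$.

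By Lemma~\ref{compact}, a subsequence of $v(\rho\cdot)/\|v\|_\rho$ converges to a non-zero entire Jacobi field $J$. Its exponents are less than $\gamma$, by maximality. They are greater than $\lambda-1/2$, by Corollary~\ref{secant}. So $J$ is $\lambda$-homogeneous.

Since $\rho^\eps\le Cd$, we also get from \eqref{norm} that
\[
\rho\|\partial_ev\|_\rho\le Cd\rho^\gamma=o(\|v\|_\rho)\qquad\text{for unit vectors }e\in V .
\]
Thus $J\in\mathcal P$. But $\ell(J)=0$ by \eqref{norm}, so $J=0$, a contradiction.

\smallskip
By Step 4 and Lemma~\ref{clean},
\[
t(x')-t(x)\le\delta^{(1-\eps)(\lambda+2-\omega-2\eps)-o(1)}\qquad\text{as }x'\to x\text{ in }F .
\]
Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Points with frequency $2$ and $2+2s$}\label{s:poly}

In this section $\lambda=2+\omega$ with $\omega\in\{0,2s\}$. The symbol $\widehat P$ denotes the Neumann extension if $\omega=0$, and the Dirichlet extension if $\omega=2s$. Every number in $(0,K-1)$ outside $\omega+\N$ is a gap.

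\begin{proposition}\label{poly}
Let $F_k$ be the set of points of frequency $\lambda$ with $\rank p_x=k$ and $V(x)=\ker p_x$. Then $F_k=F_k'\cup F_k''$, where $F_k'\in\Clean(5)$ and $\dim_\HH F_k''\le n-k-1$. If $k=n$, then $F_k''$ is empty.
\end{proposition}

\begin{proof}
Fix $x\in F_k$, and put $u=u^x$, $p=p_x$ and $L=\ker p$. A \emph{model} at $x$ is a polynomial
\[
P=f_1^2+\dots+f_k^2,\qquad \deg f_i\le3,\quad f_i(0)=0,
\]
whose quadratic part is $p$. The linear parts $\ell_i$ of the $f_i$ then form a basis of the linear forms that vanish on $L$. Since $P\ge0$, the function $u-\widehat P$ is of kind (d).

We say that the model has \emph{order} $m$ if $\|u-\widehat P\|_r=O(r^{m+\omega-1/2})$. By (P2), $1/2$ can then be replaced by any $\eps>0$. Let $m(x)$ be the largest $m\in\{2,3,4,5\}$ for which a model of order $m$ exists. We put
\[
F_k'=\{m(x)=5\},\qquad F_k''=F_k\setminus F_k' .
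\]

\smallskip
\noindent\textbf{Step 1.} \emph{We have $m(x)\ge3$.} Otherwise $u-\widehat p$ escapes at a small radius $r_1$, for the gap $\lambda+1/2$. Let $Q$ be a small quadratic form invariant along $L$. Then $p+Q\ge0$, and $v_Q=u-\widehat p-\widehat Q$ also escapes at $r_1$. It satisfies \eqref{down} for the gap $\lambda-1/2$.

Let $Q_r$ minimize $\|v_Q\|_r$ among the forms invariant along $L$. Then $Q_r\to0$ as $r\to0$. By (P1), a sequence of the functions $v_{Q_r}(r\cdot)/\|v_{Q_r}\|_r$ converges to a non-zero $\lambda$-homogeneous Jacobi field $J$. By minimality, $J$ is orthogonal in $L^2(B_1)$ to $\widehat Q$ for every such form $Q$.

On the other hand $L=V(x)$, so (P2) gives $r\|\partial_eu\|_r=O(r^{\lambda+3/4})$ for $e\in L$. Since $\|v_{Q_r}\|_r\ge cr^{\lambda+1/2}$, the field $J$ is invariant along $L$. So it is orthogonal to itself, a contradiction.

\smallskip
\noindent\textbf{Step 2.} \emph{The remainder when $m=m(x)\in\{3,4\}$.} Let $P$ be a model of order $m$. Let $\I$ be the space of $m$-homogeneous polynomials that vanish on $L$. Write $Q\in\I$ as $2\sum\ell_ig_i$, with $g_i$ homogeneous of degree $m-1$ and linear in $Q$. Then
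\[
P_Q=\sum_i(f_i+g_i)^2
\]
is again a model of order $m$. Since $m\ge3$, the polynomial $P_Q-P-Q$ has only terms of degree greater than $m$, with coefficients $O(|Q|+|Q|^2)$.

Let $Q_r\in\I$ minimize $\|u-\widehat P-\widehat Q\|_r$. Then $|Q_r|\le Cr^{-1/10}$, and
\begin{equation}\label{err}
\|\widehat{P_{Q_r}}-\widehat P-\widehat{Q_r}\|_r\le Cr^{m+\omega+4/5}.
\end{equation}
Given $r_j\to0$, put $Q_j=Q_{r_j}$, $P_j=P_{Q_j}$ and $v_j=u-\widehat{P_j}$. We claim that, along a subsequence,
\begin{equation}\label{rem}
\|v_j\|_{r_j}\ge cr_j^{m+\omega+1/2},\qquad \frac{v_j(r_j\cdot)}{\|v_j\|_{r_j}}\to\widehat H\quad\text{in }L^2_{\rm loc}(\R^{n+1}),
\end{equation}
where $H$ is $m$-homogeneous and does not vanish identically on $L$.

Note that $\|u-\widehat{P_Q}\|_r\le\eta\|u\|_r$ whenever $r$ and $|Q|r$ are small, so \eqref{3a} is available at those radii. We show that $v_j$ escapes, for the gap $m+\omega+1/2$, at a radius $r_1\gg r_j$ with $M(r_1/2)\ge c$. There are two cases.

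If $Q_j\to Q_\infty$, then $P_{Q_\infty}$ does not have order $m+1$. So $u-\widehat{P_{Q_\infty}}$ escapes at a small radius, and so does $v_j$ for large $j$.

If $|Q_j|\to\infty$, take $r_1=|Q_j|^{-2}\ge cr_j^{1/5}$. Then $\|v_j+\widehat{Q_j}\|_{r_1}=o(\|\widehat{Q_j}\|_{r_1})$. Hence $M(r_1/2)/M(r_1)\to\sqrt2$ and $M(r_1)\to\infty$, so $v_j$ escapes at $r_1$.

In both cases $v_j$ also satisfies \eqref{down} for the gap $m+\omega-1/2$. Now \eqref{up} and (P1) give \eqref{rem}, with $H\ne0$ homogeneous of degree $m$. By minimality and \eqref{err}, $\widehat H$ is orthogonal to $\widehat Q$ for all $Q\in\I$. So $H\notin\I$, which proves the claim.

\smallskip
\noindent\textbf{Step 3.} \emph{Comparison of two points.} Fix $m\in\{3,4,5\}$ and $\eps\in(0,1/10]$, and choose a model of order $m$ at each point with $m(x)=m$. Split these points into countably many pieces on which the following are uniformly controlled:
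\begin{itemize}
\item the coefficients of the $f_i$, and a lower bound for the non-zero eigenvalues of $p_x$;
\item the constant in $\|u^x-\widehat P\|_r\le Cr^{m+\omega-\eps}$ for $r\le1/C$;
\item the constant $\eta$ of Lemma~\ref{three} for the gap $m+\omega-1/2$.
\end{itemize}
Let $x_j$ and $x$ lie in one piece, with $r_j\to0$ and $(x_j-x)/r_j\to e$. Then $e\in L$ by Proposition~\ref{first}. Also $p_{x_j}\to p$, since $u^{x_j}\to u$ and the expansions are uniform.

Let $P_j$ and $P_j'$ be the models at $x$ and at $x_j$. If $m<5$, both are modified at the radius $r_j$ as in Step 2. With $T_j$ and $h_j$ as in Lemma~\ref{clean}, put
\[
v_j=u-\widehat{P_j},\qquad v_j'=u^{x_j}-\widehat{P_j'},\qquad S_j=T_jP_j'-P_j .
\]
Then
\begin{equation}\label{id}
h_j=T_jv_j'-v_j+\widehat{S_j}.
\end{equation}
We rescale by $r_j$ and divide by
\[
N_j=\|v_j\|_{r_j}+\|h_j\|_{r_j}+\|\widehat{S_j}\|_{r_j}.
\]
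The degrees of the $S_j$ are bounded. So, along a subsequence, the last term of \eqref{id} converges to $\widehat S$ for some polynomial $S$.

\emph{The polynomial $S$ vanishes on $L$.} Indeed $S_j\ge0$ on $\{P_j=0\}$, and $S_j\le0$ on $\{T_jP_j'=0\}$. For both models, the maps $r_j^{-1}(f_1,\dots,f_k)(r_j\cdot)$ converge in $C^1_{\rm loc}$, along a subsequence, to surjective linear maps with kernel $L$. So every point of $L=L+e$ is a limit of points of each of the two rescaled zero sets.

\smallskip
\noindent\textbf{Step 4.} \emph{The case $m=5$.} Take $r_j=|x_j-x|$, and suppose that $\|h_j\|_{r_j}/r_j^{5+\omega-\eps}\to\infty$. Then $v_j$ and $T_jv_j'$ disappear in the limit of \eqref{id}. So $\widehat S$ is non-zero and does not change sign. By Lemma~\ref{spectrum}~i), $S$ is a non-zero constant. This contradicts $S|_L=0$.

Hence $\|h_j\|_{r_j}\le Cr_j^{5+\omega-\eps}$, and Lemma~\ref{lower} gives $t(x_j)-t(x)\le C|x_j-x|^{5-2\eps}$. Thus $F_k'\in\Clean(5)$.

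\smallskip
\noindent\textbf{Step 5.} \emph{The cases $m=3,4$.} Given $r_j\to0$, pass to a subsequence satisfying \eqref{rem}. Then $N_j\ge cr_j^{m+\omega+1/2}$, and the term $v_j$ converges to $\alpha\widehat H$ for some $\alpha\ge0$. The coefficients of $S_j$ of degree greater than $m$ are $O(r_j^{-1/5})$. So $\deg S\le m$.

By \eqref{harn} and \eqref{id}, the normalized functions $v_j'$ are locally bounded in $L^2$, with uniform polynomial growth. By Lemma~\ref{compact} they converge, along a subsequence, to $\widehat{H'}$ for some polynomial $H'$. By \eqref{down} at the points $x_j$, the polynomial $H'$ has no terms of degree less than $m$. By minimality and \eqref{err}, $\widehat{H'}$ is orthogonal to $\widehat Q$ for all $Q\in\I$.

The limit of the right-hand side of \eqref{id} does not change sign. By Lemma~\ref{spectrum}~i), there is a constant $c_0$ such that
\[
H'(\cdot-e)-\alpha H+S=c_0 .
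\]
It follows that $H'$ is $m$-homogeneous or zero, and that $H'(\cdot-e)=\alpha H+c_0$ on $L$.

If $\alpha=0$, then $H'\in\I$ and $c_0=0$. Orthogonality gives $H'=0$, and then $S=0$. So all three terms of $N_j$ are $o(N_j)$, which is absurd. Thus $\alpha>0$.

Comparing the terms of degree $m$ gives $H'=\alpha H$ on $L$. Comparing those of degree $m-1$ then shows that $e$ belongs to
\[
\Pi=\{e\in L:\ \partial_eH=0\text{ on }L\}.
\]
This space depends only on $x$ and on the subsequence of radii. It is a proper subspace of $L$, because $H|_L\ne0$. By Lemma~\ref{gmt}~i), each piece has dimension at most $n-k-1$. If $k=n$, then $L=0$, and Step 2 shows that $F_k''$ is empty.
\end{proof}

\section{Proof of generic regularity}

\begin{proof}[Proof of Theorem~\ref{ext}]
Split $E\setminus E_0$ into countably many sets on which $|u^x|\le C|X|^{K-10}$ holds uniformly. By \eqref{harn} with $r=|x'-x|$, we get $E\setminus E_0\in\Clean(K-11)$. This set has dimension at most $n$, and $K-11>n$. So it occurs only for a set of parameters of dimension at most $n/(K-11)<1$.

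We claim that $E_0$ is covered by the sets of Table~\ref{tab}, with the stated bounds. Here a negative dimension is read as zero.

Suppose first that $\lambda\notin\{2,2+2s\}$. The dimensions in both rows come from Proposition~\ref{first}~i). If $\dim V=n-1$, then $\lambda$ is one of finitely many planar frequencies, and $\lambda-\omega\ge3$. Proposition~\ref{rigid} gives the exponent $5$. If $\dim V\le n-2$, Proposition~\ref{first}~ii) gives the exponent $4-\kappa$.

Suppose next that $\lambda\in\{2,2+2s\}$, and recall that $V(x)\subset\ker p_x$. All these points lie in $\Clean(3)$, which settles the row $\dim V\le n-3$. If $\dim V\ge n-2$, then either we are in case (B) of Proposition~\ref{rigid}, or $x\in F_1\cup F_2$.
\begin{itemize}
\item In case (B) the dimension is at most $n-2$, and the exponent is $4$.
\item The set $F_1'\cup F_2'$ has dimension at most $n-1$, and exponent $5$ by Proposition~\ref{poly}.
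\item The set $F_1''$ has dimension at most $n-2$ by Proposition~\ref{poly}, and exponent $4$ by case (A) of Proposition~\ref{rigid}.
\item The set $F_2''$ has dimension at most $n-3$ by Proposition~\ref{poly}, and exponent $3$.
\end{itemize}
This proves the claim.

In every row, the dimension minus the cleaning exponent is at most $n-6+\kappa$. For $n\ge6$ the theorem follows from Lemma~\ref{gmt}~ii). For $n\le5$ the same lemma gives
\[
\dim_\HH t(E)\le\max\Big\{\frac{n-1}5,\ \frac{n-2}{4-\kappa},\ \frac{n-3}3,\ \frac n{K-11}\Big\}.
\]
The third term is at most the first, and $K$ is arbitrary. The resulting bound is less than $1$, because $\kappa<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite[Lemma 8.1]{CC}, after a dilation and multiplication by a constant, the even $L_a$-harmonic extensions of $v_t+t$ form a monotone family. All the free boundaries lie in $B_1$, since they are contained in the closure of $\{\vf>0\}$ for $t>0$. Theorem~\ref{ext} then gives the statements on $\Deg(v_t)$. When this set is empty, the free boundary is smooth by \cite{JN,KRS}.
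\end{proof}

\end{document}
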